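\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\fe}{\mathfrak{e}}
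\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Threshold Classification and the Sharp Scattering Bound for the Elliptic-Elliptic Davey-Stewartson System at $L^{2}$-Critical Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we classify all $L^{2}(\R^{2})$ solutions of the elliptic-elliptic Davey-Stewartson system whose mass is at most the ground state mass $M_{*}$. Such a solution scatters unless it is, up to symmetries, a ground state soliton or the pseudoconformal transform of one. We also show that the largest value of $\|u\|_{L_{t,x}^{4}}^{4}$ among solutions of mass at most $M<M_{*}$ is comparable to $M^{2}(M_{*}-M)^{-1/2}$. Both results improve a theorem of Rosenzweig, which gives scattering with an unspecified bound strictly below $M_{*}$. They hold for all values of the parameters, and we assume neither uniqueness nor nondegeneracy of ground states. When there are finitely many ground states modulo symmetries, we find the exact asymptotic constant in the bound. The bound appears to be new even for the cubic NLS.
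\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The Davey-Stewartson System}
The elliptic-elliptic Davey-Stewartson system \cite{DS} reads
\begin{equation}\label{eq:system}
\begin{cases}
(i\partial_{t}+\Delta)u=\mu|u|^{2}u+(\partial_{1}\varphi)u,\\
\alpha\partial_{1}^{2}\varphi+\partial_{2}^{2}\varphi=-\gamma\partial_{1}(|u|^{2}),
\end{cases}
\qquad (t,x)\in\R\times\R^{2},
\end{equation}
with $\mu=\pm1$ and $\alpha,\gamma>0$. Eliminating $\varphi$ leaves the equation
\begin{equation}\label{eq:DS}
(i\partial_{t}+\Delta)u=F(u)\coloneqq-\cL(|u|^{2})u,
\end{equation}
where $\cL$ is the Fourier multiplier with symbol $m(\xi)=-\mu+\gamma\xi_{1}^{2}/(\alpha\xi_{1}^{2}+\xi_{2}^{2})$. We allow \emph{any real, even symbol $m\in C^{\infty}(\R^{2}\setminus\{0\})$ which is homogeneous of degree zero}. The choice $m\equiv1$ gives the focusing cubic NLS.

The conserved mass and energy are
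\[
M(f)\coloneqq\|f\|_{2}^{2},\qquad E(f)\coloneqq\|\nabla f\|_{2}^{2}-\tfrac12\cP(f),\qquad\text{where}\quad \cP(f)\coloneqq\int_{\R^{2}}\cL(|f|^{2})|f|^{2}dx.
\]
Let $G$ be the group of unitary maps $gf(x)=\lambda^{-1}e^{i\theta}e^{ix\cdot\xi}f((x-y)/\lambda)$, where $\theta\in\R/2\pi\Z$, $\xi,y\in\R^{2}$, and $\lambda>0$. It acts on solutions by
\[
(T_{g}u)(t,x)\coloneqq\lambda^{-1}e^{i\theta}e^{ix\cdot\xi-it|\xi|^{2}}u\Big(\frac{t}{\lambda^{2}},\frac{x-y-2\xi t}{\lambda}\Big).
\]
The equation is also preserved by time translation, by the time reversal $u\mapsto\bar{u}(-t)$, and by the pseudoconformal involution
\begin{equation}\label{eq:pc}
u\mapsto|t|^{-1}e^{i|x|^{2}/4t}u(-1/t,x/|t|),
\end{equation}
which normalizes the group $\{T_{g}\}$.

\begin{mydef}[Solution, blowup, scattering]
A \emph{solution} is a function in $C_{t}^{0}L_{x}^{2}\cap L_{t,loc}^{4}L_{x}^{4}$ satisfying Duhamel's formula for \eqref{eq:DS}. We take it on its maximal lifespan $(T_{-},T_{+})$. Put $S_{I}(u)\coloneqq\|u\|_{L^{4}(I\times\R^{2})}^{4}$, and write $S$, $S_{\geq t}$, $S_{\leq t}$ when $I$ is the whole lifespan or the part after or before $t$. We say that $u$ \emph{blows up forward} if $S_{\geq t}(u)=\infty$, and that it \emph{scatters forward} if $T_{+}=\infty$ and $e^{-it\Delta}u(t)$ converges in $L^{2}$ as $t\to\infty$. The backward notions are symmetric. Finally,
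\[
L(M)\coloneqq\sup\{S(u):M(u)\leq M\}.
\]
\end{mydef}

The threshold mass is
\[
M_{*}\coloneqq\inf\big\{2M(f)\|\nabla f\|_{2}^{2}/\cP(f): f\in H^{1},\ \cP(f)>0\big\}\in(0,\infty],
\]
so that we have the sharp Gagliardo-Nirenberg inequality
\begin{equation}\label{eq:GN}
E(f)\geq\Big(1-\frac{M(f)}{M_{*}}\Big)\|\nabla f\|_{2}^{2}.
\end{equation}
Testing with elongated Gaussians shows that $M_{*}=\infty$ exactly when $m\leq0$. For \eqref{eq:system}, this means $\mu=1$ and $\gamma\leq\alpha$.

A \emph{ground state} is a function $Q\in H^{1}$ with $M(Q)=\|\nabla Q\|_{2}^{2}=M_{*}$ and $E(Q)=0$. When $M_{*}<\infty$, ground states exist, are Schwartz functions, and solve $\Delta Q-Q+\cL(|Q|^{2})Q=0$; see Cipolatti \cite{Cip}, Papanicolaou, Sulem, Sulem, and Wang \cite{PSSW}, and lemma \ref{lem:GS} below. We write $\cG$ for the set of ground states with $\int x|Q|^{2}=0$. It is compact in $H^{1}$. Each $Q\in\cG$ produces two solutions which blow up forward:
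\begin{equation}\label{eq:examples}
u_{Q}(t,x)\coloneqq e^{it}Q(x),\qquad u_{Q}^{\sharp}(t,x)\coloneqq|t|^{-1}e^{i|x|^{2}/4t-i/t}Q(x/|t|)\quad(t<0).
\end{equation}

Ghidaglia and Saut \cite{GS} developed the local and small data theory. The large data problem below the threshold was solved by Rosenzweig.

\begin{thm}[Scattering below the threshold, \cite{Ros}]\label{thm:Ros}
Consider \eqref{eq:system} with $\alpha=\gamma=1$ and $\mu=\pm1$. Then $L(M)<\infty$ for every $M<M_{*}$. In particular, solutions with mass less than $M_{*}$ are global and scatter.
\end{thm}

\subsection{Main results}
Theorem \ref{thm:Ros} leaves two questions open.

\begin{prob}[Threshold problem]
Are the solutions \eqref{eq:examples} the only obstructions to scattering at mass $M_{*}$? How fast does $L(M)$ diverge as $M\uparrow M_{*}$?
\end{prob}

For the mass-critical NLS, the first question was answered by Merle \cite{Merle} for finite-time blowup in $H^{1}$, by Killip, Li, Visan, and Zhang \cite{KLVZ} for global radial $H^{1}$ solutions in dimensions at least four, and by Dodson \cite{Dod23} for general $L^{2}$ data in a range of dimensions including two. Recently, Ma, Miao, and Zheng \cite{MMZ}, building on \cite{MMRZ}, treated the mass-critical Hartree equation under the hypothesis that the ground state is unique and nondegenerate. Both $L^{2}$ proofs rest on the coercivity of the linearized energy. For \eqref{eq:system}, uniqueness is recorded as open in \cite{Rich,Ros}, and we know of no later proof. The threshold results for \eqref{eq:system} known to us concern mass concentration and the profile of finite-time blowup solutions in $H^{1}$ (\cite{Rich,LZLW}).

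As for the second question, Duyckaerts, Merle, and Roudenko \cite{DMR} studied $L(M)$ for the NLS as $M\to0$. The growth of the scattering size near an energy threshold was found by Duyckaerts and Merle \cite{DM} for energy-critical equations and by Ma \cite{Ma} for the intercritical NLS. We know of no earlier upper bound for the rate of divergence of $L(M)$ at the ground state mass, even when $m\equiv1$.

We answer both questions for every symbol $m$ as above.

\begin{thm}[Classification]\label{thm:class}
We have $L(M)<\infty$ for every $M<M_{*}$. Suppose that $M_{*}<\infty$ and that $u$ is a solution with $M(u)=M_{*}$. Then either $u$ scatters forward with $S_{\geq t}(u)<\infty$, or there are $Q\in\cG$, $g\in G$, and $T\in\R$ such that
\[
u(\cdot+T)=T_{g}u_{Q}\qquad\text{or}\qquad u(\cdot+T)=T_{g}u_{Q}^{\sharp}.
\]
The time-reversed statement holds as well.
\end{thm}

For $Q\in\cG$, set $\nu(Q)\coloneqq\|Q\|_{4}^{4}$ and $\sigma(Q)\coloneqq\|xQ\|_{2}$. Let $\nu_{+},\sigma_{+}$ be the maxima and $\nu_{-},\sigma_{-}$ the minima of these functions on $\cG$. All four numbers are finite and positive.

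\begin{thm}[Sharp scattering bound]\label{thm:bound}
Suppose that $M_{*}<\infty$. Then
\begin{equation}\label{eq:order}
L(M)\sim\frac{M^{2}}{\sqrt{M_{*}-M}},\qquad 0<M<M_{*},
\end{equation}
with constants depending only on $m$. More precisely, as $\delta\downarrow0$,
\begin{equation}\label{eq:twosided}
\frac{\pi}{2}\nu_{-}\sigma_{-}-o(1)\leq\sqrt{\delta}\,L(M_{*}-\delta)\leq\frac{\pi}{2}\nu_{+}\sigma_{+}+o(1).
\end{equation}
If $\cG$ is finite modulo phase rotations, then
\begin{equation}\label{eq:exact}
\lim_{\delta\downarrow0}\sqrt{\delta}\,L(M_{*}-\delta)=\frac{\pi}{2}\max_{Q\in\cG}\|Q\|_{4}^{4}\|xQ\|_{2}.
\end{equation}
\end{thm}

\begin{remark}
The ground state of the cubic NLS is unique \cite{Kwong}, so \eqref{eq:exact} applies to that equation. We do not prove that $\cG$ is finite modulo phase for \eqref{eq:system}. Finiteness is needed only for \eqref{eq:exact}; theorem \ref{thm:class}, \eqref{eq:order}, and \eqref{eq:twosided} are unconditional. When $M_{*}=\infty$, we obtain no explicit bound for $L$.
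\end{remark}

\subsection{Outline of the proof}
\subsubsection{Concentration compactness and rigidity}
Following Kenig and Merle \cite{KM} and Tao, Visan, and Zhang \cite{TVZ}, we first consider solutions of minimal mass which blow up in both directions. We show that each of them comes arbitrarily close to $\cG$ modulo $G$. Such sequential convergence was proved for the NLS by Fan \cite{Fan} and Dodson \cite{Dod21}. We use Dodson's scheme from \cite{Dod15,Dod16}: a long-time Strichartz estimate, the dichotomy between rapid cascades and quasi-solitons, and a Morawetz weight with a slowly varying scale. The long-time estimate of \cite{Ros} is stated only for minimal counterexamples below the threshold, so we prove our own. Theorem \ref{thm:Ros} is recovered along the way.

\subsubsection{Solutions near the ground states}
Near $\cG$, we show that a truncated virial functional $\cM$ obeys a discrete version of the Riccati inequality
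\begin{equation}\label{eq:heur}
\frac{d\cM}{ds}\geq2(\cM^{2}+\delta\sigma^{2}),\qquad\delta=M_{*}-M(u),
\end{equation}
where $s$ is rescaled time. If $\delta>0$, this limits the time spent near $\cG$ to about $\pi/(2\sigma\sqrt{\delta})$, which is the source of theorem \ref{thm:bound}. If $\delta=0$, it forces polynomial convergence to $\cG$. We then finish as in \cite{Dod23}, using almost monotonicity of the scale, a truncated energy, and the pseudoconformal transformation.

\subsection{New difficulties at the threshold}
\subsubsection{Difficulty 1: Degenerate ground states}
Without nondegeneracy, the energy need not control the squared distance to $\cG$. It does control the squared distance to a fixed bounded set of Schwartz functions (lemma \ref{lem:GS}), and this suffices. On each unit of rescaled time, we compare $u$ with an exact Schwartz solution. Positivity comes from applying \eqref{eq:GN} to a truncation of $u$, multiplied by a quadratic phase as in Banica's inequality \cite{Ban}.

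\subsubsection{Difficulty 2: The nonlocal potential}
The kernel of $\cL$ is not integrable, which obstructs bilinear estimates for the low-frequency part of $\cL(|u|^{2})$. We dominate this potential by smoothed one-dimensional marginals of the low-frequency mass density, and we prove a local smoothing estimate with these marginals as weights. The idea of testing against marginals comes from the bilinear virial identities of Planchon and Vega \cite{PV}. Related arguments for local nonlinearities appear in recent work of Su and Zhao \cite{SZ} and Wang \cite{Wang}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains the local theory, the variational lemmas, and a localized virial identity. Section \ref{sec:MMB} carries out the concentration compactness step, and section \ref{sec:LTSE} proves the long-time Strichartz estimate. Sections \ref{sec:RFC} and \ref{sec:QS} establish sequential convergence. Section \ref{sec:near} treats solutions near $\cG$, and section \ref{sec:proofs} proves the main results.

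\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
We write $D=-i\nabla$, $\ip{f,h}=\int f\bar{h}$, and $\ip{x}=(1+|x|^{2})^{1/2}$. The norm $\|\cdot\|_{p}$ is spatial, and $\cS$ is the Schwartz space. The \emph{spectrum} of a function is the support of its spatial Fourier transform. Implicit constants may depend on $m$ and on an upper bound for the mass. Derivatives of functionals are taken in the real sense.

Fix a radial $\phi\in C_{c}^{\infty}(\R^{2})$ with $1_{|\xi|\leq1}\leq\phi\leq1_{|\xi|\leq2}$. For $N>0$, let $P_{\leq N}=\phi(D/N)$, $P_{>N}=1-P_{\leq N}$, $f_{\leq N}=P_{\leq N}f$, and $f_{>N}=P_{>N}f$. We also set $P_{\xi,>N}=1-\phi((D-\xi)/N)$.

If $g_{n}$ leaves every compact subset of $G$, then $g_{n}\to0$ weakly. Thus the action of $G$ is \emph{proper}: if $f,f'$ range over a compact subset of $L^{2}\setminus\{0\}$ and $\|gf-f'\|_{2}\leq\frac12\|f'\|_{2}$, then $g$ stays in a compact set.

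\subsection{Local theory}
The following facts are standard consequences of the Strichartz estimates; see \cite{GS} and \cite[section 3.2]{Ros}. Their proofs use only the stated properties of $m$, which make $\cL$ bounded on $L^{p}$ for $1<p<\infty$.

\begin{lemma}\label{lem:local}
\begin{enumerate}[(i)]
\item Every $u_{0}\in L^{2}$ generates a unique solution. It conserves mass and is locally in $L_{t}^{3}L_{x}^{6}$. If it does not blow up forward, it scatters forward. Every $L^{2}$ function is the asymptotic state of a solution defined near $t=+\infty$. If $0\in I$ and $S_{I}(e^{it\Delta}u_{0})$ is small, then $S_{I}(u)\sim S_{I}(e^{it\Delta}u_{0})$. In particular, $L(M)\sim M^{2}$ for small $M$.
\item (Stability) Let $\tilde{u}$ have bounded mass and solve \eqref{eq:DS} on $I\ni t_{0}$ up to an error $e$, with $S_{I}(\tilde{u})\leq A$. If $\epsilon\coloneqq\|u(t_{0})-\tilde{u}(t_{0})\|_{2}+\|e\|_{L_{t,x}^{4/3}}$ is small in terms of $A$, then $u$ exists on $I$ and $\|u-\tilde{u}\|_{L_{t}^{\infty}L_{x}^{2}\cap L_{t}^{3}L_{x}^{6}}\lesssim_{A}\epsilon$.
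\item $H^{1}$ solutions conserve energy. If $0\in I$, and $|I|$ and $S_{I}(u)$ are bounded, then data in a bounded subset of $\cS$ give solutions which stay in a bounded subset of $\cS$ on $I$.
\end{enumerate}
\end{lemma}

We also use the local smoothing estimate (\cite{CS,BK})
\begin{equation}\label{eq:Kato}
\|\ip{x}^{-3/4}e^{it\Delta}f_{>N}\|_{L_{t,x}^{2}}\lesssim N^{-1/2}\|f_{>N}\|_{2}.
\end{equation}

\subsection{Ground states}
In this subsection, $M_{*}<\infty$. The homogeneous quartic polynomial
\[
\cJ(f)\coloneqq M(f)\|\nabla f\|_{2}^{2}-\tfrac12M_{*}\cP(f)=M_{*}E(f)+(M(f)-M_{*})\|\nabla f\|_{2}^{2}
\]
is nonnegative on $H^{1}$. By Taylor's formula, on bounded subsets of $H^{1}$,
\begin{equation}\label{eq:gradJ}
\|\cJ'(f)\|_{H^{-1}}\lesssim\cJ(f)^{1/2}.
\end{equation}
If $M(f)=\|\nabla f\|_{2}^{2}=M_{*}$, then $\cJ'(f)=2M_{*}((1-\Delta)f+F(f))$.

\begin{lemma}\label{lem:GS}
\begin{enumerate}[(i)]
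\item If $M(\psi_{j})\leq M_{*}=\|\nabla\psi_{j}\|_{2}^{2}$ and $E(\psi_{j})\to0$, then a subsequence converges in $H^{1}$, after translations, to a ground state.
\item Ground states are Schwartz functions. The set $\cG$ is nonempty, compact in $H^{1}$, and bounded in $\cS$.
\item If $M(\psi)=\|\nabla\psi\|_{2}^{2}=M_{*}$ and $E(\psi)=\beta^{2}$ is small, then after a translation of $\psi$ there is $q$ in a fixed bounded subset of $\cS$ with
\[
M(q)=M_{*},\qquad\|\psi-q\|_{H^{1}}\lesssim\beta,\qquad E(q)\lesssim\beta^{2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Since $\cP(\psi_{j})\to2M_{*}$, we have $\|\psi_{j}\|_{4}\gtrsim1$. By Lieb's lemma \cite{Lieb}, we may assume after translations that $\psi_{j}=Q+r_{j}$, where $Q\neq0$ and $r_{j}\rightharpoonup0$ in $H^{1}$. By Rellich's theorem, $Qr_{j}\to0$ and $|r_{j}|^{2}\rightharpoonup0$ in $L^{2}$. Hence $E(\psi_{j})=E(Q)+E(r_{j})+o(1)$, while $M(r_{j})\leq M_{*}-M(Q)+o(1)$. Now \eqref{eq:GN} gives $\nabla r_{j}\to0$ and $E(Q)=0$. The latter forces $M(Q)=M_{*}$, so $r_{j}\to0$ in $H^{1}$.

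(ii) Applying (i) to an optimizing sequence for $M_{*}$ produces a ground state. Fix any ground state $Q$, and consider solutions of
\begin{equation}\label{eq:elliptic}
(1-\Delta)q+F(q)=h,
\end{equation}
where $h$ ranges over a bounded subset of a finite-dimensional subspace of $C_{c}^{\infty}$. By \eqref{eq:gradJ}, $Q$ is a solution with $h=0$. We claim that the solutions in a small $H^{1}$ neighborhood of $Q$ are bounded in $\cS$. Bootstrapping bounds them in every $H^{k}$. By interpolation, $\cL(|q|^{2})$ is uniformly close to $\cL(|Q|^{2})$, so it is at most $1/2$ outside a fixed ball. Kato's inequality gives $\Delta|q|\geq|q|/2$ outside a fixed ball, and therefore $|q|\lesssim e^{-|x|/2}$. Interpolation proves the claim. Together with (i), it gives (ii), since the centers of mass converge along any convergent sequence of ground states.

(iii) By (i) and (ii), it suffices to treat $\psi$ in a small neighborhood of a fixed $Q\in\cG$. Put $\Psi(f)=-(1-\Delta)^{-1}F(f)$. By \eqref{eq:gradJ}, $\|\psi-\Psi(\psi)\|_{H^{1}}\lesssim\beta$. Multiplication by $Q$ is compact from $H^{1}$ to $L^{2}$, and so is multiplication by $\cL(|Q|^{2})$. Thus $\Psi'(Q)$ is compact on $H^{1}$. Choose a finite rank orthogonal projection $\Pi$ of $H^{1}$, with range in $C_{c}^{\infty}$, such that $\|(1-\Pi)\Psi'(Q)\|\leq1/4$. The map
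\[
q\mapsto\Pi\psi+(1-\Pi)\Psi(q)
\]
has Lipschitz constant at most $1/2$ near $Q$, and it moves $\psi$ by $O(\beta)$. So it has a fixed point $q$ with $\|q-\psi\|_{H^{1}}\lesssim\beta$. This $q$ solves \eqref{eq:elliptic} with $h=(1-\Delta)\Pi(\psi-\Psi(q))$, and is therefore bounded in $\cS$. By Taylor's formula and \eqref{eq:gradJ}, $\cJ(q)\lesssim\beta^{2}$. Multiplying $q$ by a constant $1+O(\beta)$ arranges that $M(q)=M_{*}$, and then $E(q)=\cJ(q)/M_{*}\lesssim\beta^{2}$.
\end{proof}

\begin{mydef}[Defect]
For $f\in L^{2}$ with $M(f)\leq M_{*}$, define $\sd(f)\geq0$ by
\[
\sd(f)^{2}\coloneqq M_{*}-M(f)+\inf\big\{\|gf-\psi\|_{2}^{2}+E(\psi): g\in G,\ M(\psi)=\|\nabla\psi\|_{2}^{2}=M_{*}\big\}.
\]
\end{mydef}

The defect is bounded, continuous, and $G$-invariant. By lemma \ref{lem:GS}, $\sd(f_{j})\to0$ if and only if the $L^{2}$ distance from $f_{j}$ to the closed set $G\cG$ tends to zero. Moreover, for every nonzero $\psi\in H^{1}$ with $M(\psi)\leq M_{*}$,
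\begin{equation}\label{eq:defect}
\sd(f)^{2}\lesssim M_{*}-M(f)+\|f-\psi\|_{2}^{2}+E(\psi)/\|\nabla\psi\|_{2}^{2}.
\end{equation}
Indeed, we may assume that $\beta\coloneqq E(\psi)/\|\nabla\psi\|_{2}^{2}\leq1/2$. By \eqref{eq:GN}, $M(c\psi)=M_{*}$ for some $1\leq c\leq1+O(\beta)$. Then $E(c\psi)/\|\nabla(c\psi)\|_{2}^{2}=1-c^{2}(1-\beta)\leq\beta$, and we use a dilate of $c\psi$ in the infimum.

\subsection{A localized virial identity}
Fix a smooth convex radial function $a$ which equals $|x|^{2}/2$ for $|x|\leq1$ and is an affine function of $|x|$ for $|x|\geq2$. For $r>0$, put $b_{r}(x)=r\nabla a(x/r)$, $\chi_{r}(x)=\phi(2x/r)$, and
\[
B_{r}\coloneqq\tfrac12(b_{r}\cdot D+D\cdot b_{r}),\qquad\sA\coloneqq\tfrac12(x\cdot D+D\cdot x).
\]
If $(i\partial_{t}+\Delta)v=F(v)+\cN$, then
\begin{equation}\label{eq:virial}
\frac{d}{dt}\ip{B_{r}v,v}=\cD_{r}(v)+2\im\ip{\cN,B_{r}v},\qquad\cD_{r}(f)\coloneqq\ip{i[-\Delta,B_{r}]f,f}+2\im\ip{F(f),B_{r}f}.
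\end{equation}
We apply this to frequency truncations of solutions. These are absolutely continuous in time with values in every $H^{k}$, since $F(u)\in L_{t,loc}^{1}L_{x}^{2}$. Set
\[
\cK_{r}(f)\coloneqq\sum_{j,k}\int(\partial_{j}\partial_{k}a)(x/r)\,\partial_{j}f\,\overline{\partial_{k}f}\,dx,\qquad\tau_{r}(f)\coloneqq\int_{|x|\geq r/4}\big(r^{-2}|f|^{2}+|f|^{4}\big)dx.
\]

\begin{lemma}\label{lem:virial}
For $f\in H^{2}$, we have $\cD_{r}(f)=2\cK_{r}(f)-\cP(\chi_{r}f)+O(\tau_{r}(f))$ and $\|\nabla(\chi_{r}f)\|_{2}^{2}\leq\cK_{r}(f)+C\tau_{r}(f)$.
\end{lemma}
\begin{proof}
The second assertion follows from the convexity of $a$ and the identity $\|\nabla(\chi_{r}f)\|_{2}^{2}=\int\chi_{r}^{2}|\nabla f|^{2}-\int\chi_{r}\Delta\chi_{r}|f|^{2}$. For the first, let $\rho=|f|^{2}$. Integration by parts gives
\[
\cD_{r}(f)=2\cK_{r}(f)-\frac12\int(\Delta\nabla\cdot b_{r})\rho+T(\rho,\rho),\qquad T(\rho,\rho')\coloneqq\frac12\sum_{j}\int\rho\,[b_{r,j},\partial_{j}\cL]\rho',
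\]
and $T(\rho,\rho)=\int\rho\,b_{r}\cdot\nabla\cL\rho$. The middle term is $O(\tau_{r})$. Since $\|\nabla b_{r}\|_{\infty}\lesssim1$, Calder\'on's commutator theorem \cite{Cal} gives $|T(\rho,\rho')|\lesssim\|\rho\|_{2}\|\rho'\|_{2}$. The form $T$ is symmetric, and off the diagonal its kernel is $O(|x-y|^{-2})$.

Write $\rho=\rho_{1}+\rho_{2}$ with $\rho_{1}=|\chi_{r}f|^{2}$. On the support of $\rho_{1}$ we have $b_{r}=x$, and $\cL$ commutes with $x\cdot\nabla$. Hence $T(\rho_{1},\rho_{1})=-\cP(\chi_{r}f)$. Since $\rho_{2}$ is supported in $|x|\geq r/2$, the kernel bound gives $T(1_{|x|\leq r/4}\rho_{1},\rho_{2})=O(r^{-2}\|\rho_{2}\|_{1})$. The other terms are $O(\|1_{|x|\geq r/4}\rho\|_{2}^{2})$.
\end{proof}

\section{Minimal mass blowup solutions}\label{sec:MMB}
\subsection{The Palais-Smale condition}
Let $M_{c}\coloneqq\sup\{M:L(M)<\infty\}$. By lemma \ref{lem:local} and \eqref{eq:examples}, $0<M_{c}\leq M_{*}$. If $M_{c}=\infty$, the main theorems require no further proof, so we assume $M_{c}<\infty$.

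\begin{prop}\label{prop:PS}
Suppose that $\limsup M(u_{n})\leq M_{c}$ and that $S_{\geq0}(u_{n})$ and $S_{\leq0}(u_{n})$ tend to infinity. Then a subsequence of $u_{n}(0)$ converges in $L^{2}$ modulo $G$.
\end{prop}
\begin{proof}
This is the argument of \cite{TVZ} and \cite[section 3]{Ros}. We recall it to show that $M_{c}<M_{*}$ is not needed. The profile decomposition of Merle and Vega \cite{MV}, in the form given in \cite[section 4]{TVZ}, states that along a subsequence
\[
u_{n}(0)=\sum_{j\leq J}g_{n}^{j}e^{it_{n}^{j}\Delta}\phi^{j}+w_{n}^{J},\qquad M(u_{n})=\sum_{j\leq J}M(\phi^{j})+M(w_{n}^{J})+o(1),
\]
where $t_{n}^{j}\equiv0$ or $t_{n}^{j}\to\pm\infty$, and $\lim_{J}\limsup_{n}S(e^{it\Delta}w_{n}^{J})=0$. Moreover, for any $v^{j}\in L_{t,x}^{4}$, the functions $v_{n}^{j}\coloneqq T_{g_{n}^{j}}[v^{j}(\cdot+t_{n}^{j})]$ satisfy
\begin{equation}\label{eq:orth}
\|v_{n}^{j}v_{n}^{k}\|_{L_{t,x}^{2}}\to0\qquad(j\neq k).
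\end{equation}

Suppose that $\sup_{j}M(\phi^{j})<M_{c}$. Let $v^{j}$ be the solution with $\|v^{j}(t_{n}^{j})-e^{it_{n}^{j}\Delta}\phi^{j}\|_{2}\to0$. Then $S(v^{j})\lesssim M(\phi^{j})$. By \eqref{eq:orth}, $u_{n}^{J}\coloneqq\sum_{j\leq J}v_{n}^{j}+e^{it\Delta}w_{n}^{J}$ has $\limsup_{n}S(u_{n}^{J})$ bounded uniformly in $J$. Each cross term $\cL(v_{n}^{j}\overline{v_{n}^{k}})v_{n}^{l}$ tends to zero in $L_{t,x}^{4/3}$. For $j\neq k$, this follows from \eqref{eq:orth} and H\"older's inequality. For $j=k\neq l$, it follows in the same way after replacing $v^{j}$ in \eqref{eq:orth} by $|\cL(|v^{j}|^{2})|^{1/2}\in L_{t,x}^{4}$. Thus the error of $u_{n}^{J}$ in \eqref{eq:DS} tends to zero in $L_{t,x}^{4/3}$ as $n\to\infty$ and then $J\to\infty$. Stability bounds $S(u_{n})$, a contradiction.

Hence there is one profile, of mass $M_{c}$, and $w_{n}^{1}\to0$ in $L^{2}$. If $t_{n}^{1}\to\pm\infty$, lemma \ref{lem:local}(i) would make $S_{\geq0}(u_{n})$ or $S_{\leq0}(u_{n})$ small. So $t_{n}^{1}\equiv0$.
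\end{proof}

Let $\cC$ be the set of data of mass $M_{c}$ whose solutions blow up in both directions. By stability, the limit in proposition \ref{prop:PS} belongs to $\cC$. Thus $\cC$ is nonempty, closed, and compact modulo $G$. By properness, $\cC=G\cC_{0}$ for a compact set $\cC_{0}\subset\cC$.

\subsection{Admissible blowup solutions}
Let $u(0)\in\cC$. Partition the lifespan into intervals $J_{n}=[t_{n},t_{n+1}]$, $n\in\Z$, with $t_{0}=0$ and $S_{J_{n}}(u)=1$. Choose $g_{n}\in G$ with $u(t_{n})\in g_{n}\cC_{0}$, and denote its parameters by $\xi_{n}$, $y_{n}$, and $\lambda_{n}=1/N_{n}$. The time at which the scattering size reaches $1$ depends continuously on the datum in $\cC_{0}$. So compactness, stability, and properness give
\begin{equation}\label{eq:lc}
|J_{n}|\sim N_{n}^{-2},\qquad N_{n+1}\sim N_{n},\qquad|\xi_{n+1}-\xi_{n}|\lesssim N_{n}.
\end{equation}
With $y_{n}(t)\coloneqq y_{n}+2\xi_{n}(t-t_{n})$, they also give, uniformly in $n$,
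\begin{equation}\label{eq:loc}
1_{|x-y_{n}(t)|\geq R/N_{n}}u\to0\quad\text{and}\quad P_{\xi_{n},>RN_{n}}u\to0\quad\text{in }(L_{t}^{\infty}L_{x}^{2}\cap L_{t,x}^{4})(J_{n}\times\R^{2})\text{ as }R\to\infty.
\end{equation}

Our first goal is the following theorem.

\begin{thm}[Sequential convergence]\label{thm:seq}
If $u(0)\in\cC$, then the $L^{2}$ closure of $\{gu(t):g\in G,\ T_{-}<t<T_{+}\}$ meets $\cG$. In particular, $M_{c}=M_{*}$.
\end{thm}

\begin{mydef}
A counterexample $u$ to theorem \ref{thm:seq} is \emph{admissible} if $\xi_{0}=0$ and $N_{n}\leq1$ for all $n\geq0$.
\end{mydef}

If theorem \ref{thm:seq} fails, an admissible solution exists. If $\sup_{n\geq0}N_{n}<\infty$, we only need to apply a symmetry. Otherwise, choose $n_{j}\to\infty$ with $N_{n_{j}}=\max_{0\leq n\leq n_{j}}N_{n}$, and take a limit of $g_{n_{j}}^{-1}u(t_{n_{j}})$. By stability and properness, the solution with this datum is again a counterexample, and its scales are bounded for $n\leq0$. We then reverse time and apply a symmetry.

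\section{Long-time Strichartz estimate}\label{sec:LTSE}
\subsection{Overview}
For $\Lambda>0$, put $\kappa_{\Lambda}(x)\coloneqq\Lambda^{2}\ip{\Lambda x}^{-3}$. For a solution $u$ and a compact interval $I$, define
\[
\omega_{\Lambda}\coloneqq\kappa_{\Lambda}*|u|^{2},\qquad X_{\Lambda}(I)\coloneqq\|u_{>\Lambda}\|_{L^{4}(I\times\R^{2})}+\|\omega_{\Lambda}^{1/2}u_{>\Lambda}\|_{L^{2}(I\times\R^{2})}.
\]
We write $X_{\Lambda}(I;\xi)$ when $u_{>\Lambda}$ is replaced by $P_{\xi,>\Lambda}u$. This is $X_{\Lambda}(I)$ for a Galilean transform of $u$.

When $u(0)\in\cC$, a \emph{block} is a finite union $I$ of consecutive intervals $J_{n}$. We let $K(I)$ and $N(I)$ be the sum and the maximum of the corresponding $N_{n}$, and we let $\xi_{I}$ be the first of the corresponding $\xi_{n}$.

\begin{thm}[Long-time Strichartz estimate]\label{thm:LTSE}
Let $u(0)\in\cC$. There is a constant $C_{0}$ such that
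\[
\mathcal{X}(\Gamma)\coloneqq\sup\{X_{N}(I;\xi_{I}): I\text{ a block},\ N\geq C_{0}K(I),\ N\geq\Gamma N(I)\}
\]
tends to zero as $\Gamma\to\infty$.
\end{thm}

Steps 1--3 below apply to an arbitrary solution, and we use them again in section \ref{sec:near}. In these steps $\Lambda$ is fixed, and
\begin{equation}\label{eq:setup}
\omega=\omega_{\Lambda},\quad\sP=P_{\leq100\Lambda},\quad v=\sP u,\quad\cN=\sP F(u)-F(v),\quad\fe(t)=\|u_{>\Lambda}\|_{4}^{4}+\|\omega^{1/2}u_{>\Lambda}\|_{2}^{2}.
\end{equation}
Note that $\int_{I}\fe\lesssim X_{\Lambda}(I)^{2}$ when $X_{\Lambda}(I)\leq1$.

We record some elementary bounds. We have $\omega\lesssim\Lambda^{2}$, and $\kappa_{N}*\kappa_{\Lambda}\lesssim\kappa_{\Lambda}$ for $N\geq\Lambda$. For $p\in C_{c}^{\infty}$, Cauchy-Schwarz gives $|p(D/\Lambda)f|^{2}\lesssim\kappa_{\Lambda}*|f|^{2}$. If $\varrho$ has spectrum in $|\xi|\lesssim\Lambda$, the homogeneity of $m$ gives
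\begin{equation}\label{eq:kernels}
|\cL\varrho|\lesssim\Lambda^{2}\ip{\Lambda\,\cdot}^{-2}*|\varrho|,\qquad|\nabla\cL\varrho|\lesssim\Lambda\,\kappa_{\Lambda}*|\varrho|.
\end{equation}
Call a weight $w$ \emph{tempered} if $w(x+y)\lesssim\ip{\Lambda y}^{3}w(x)$; an example is $\omega$. Let $N\geq\Lambda$, and let $p$ be a symbol which is bounded with all its derivatives. Then $p(D/N)$ is bounded on $L^{2}(w^{\pm1}dx)$, by Schur's test over squares of side $1/\Lambda$. If $|\nabla V|\lesssim\Lambda w$, the mean value theorem and the rapid decay of the kernel of $P_{\leq N}$ give
\begin{equation}\label{eq:comm}
\|w^{-1/2}[P_{\leq N},V]f\|_{2}\lesssim\|w^{1/2}f\|_{2}.
\end{equation}

\subsection{Step 1: Frequency truncation errors}
\begin{lemma}\label{lem:flux}
Let $\Phi$ be a smooth real function, and put $\Phi_{>}=P_{>10\Lambda}\Phi$. At almost every time,
\begin{align}
|\im\ip{\cN,\Phi v}|&\lesssim\|\Phi\|_{\infty}\fe+\Lambda^{2}\|\Phi_{>}\|_{2}\,\fe^{1/2},\label{eq:flux0}\\
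|\im\ip{\cN,(\Phi D_{j}+D_{j}\Phi)v}|&\lesssim(\Lambda\|\Phi\|_{\infty}+\|\nabla\Phi\|_{\infty})\fe+\Lambda^{2}\|\nabla\Phi_{>}\|_{2}\,\fe^{1/2},\label{eq:flux1}\\
|\tfrac{d}{dt}E(v)|&\lesssim\Lambda^{2}\fe.\label{eq:flux2}
\end{align}
\end{lemma}
\begin{proof}
Write $l=u_{\leq\Lambda}$, $h=u_{>\Lambda}$, and $h'=\sP h$, so that $v=l+h'$. The part of $\cN$ with no factor of $h$ vanishes. Thus $\cN=\cN_{1}+\cN_{2}+\cN_{3}$, where
\begin{align*}
\cN_{1}&=-[\sP,\cL(|l|^{2})]h-2\sP\big(\cL(\re l\bar{h})l\big)+2\cL(\re l\bar{h}')l,\\
\cN_{2}&=-\sP\big(\cL(|h|^{2})l\big)+\cL(|h'|^{2})l,\\
\cN_{3}&=-\sP\big(\cL(2\re l\bar{h}+|h|^{2})h\big)+\cL(2\re l\bar{h}'+|h'|^{2})h'.
\end{align*}
From $|l|^{2}\lesssim\omega$, \eqref{eq:kernels}, \eqref{eq:comm}, and the $L^{2}$ boundedness of $\cL$, we get
\begin{equation}\label{eq:Nbounds}
\|\omega^{-1/2}\cN_{1}\|_{2}+\|\omega^{-1/2}\cN_{2}\|_{2}\lesssim\fe^{1/2},\qquad\|\omega^{1/2}\cN_{3}\|_{1}\lesssim\fe.
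\end{equation}
The symbol of $\cN_{1}$ contains the factor $\phi(\xi/100\Lambda)-\phi(\xi_{h}/100\Lambda)$, where $\xi$ is the output frequency, $\xi_{h}$ is the frequency of $h$, and $||\xi|-|\xi_{h}||\leq4\Lambda$. Hence $\cN_{1}$ has spectrum in $|\xi|\geq96\Lambda$.

Let $B$ be $\Phi$, $\Phi D_{j}+D_{j}\Phi$, or $\Delta$. Let $\beta$ be $\|\Phi\|_{\infty}$, $\Lambda\|\Phi\|_{\infty}+\|\nabla\Phi\|_{\infty}$, or $\Lambda^{2}$, respectively. Then $|Bv|\lesssim\beta\omega^{1/2}$ and $\|\omega^{1/2}Bh'\|_{2}\lesssim\beta\fe^{1/2}$. By \eqref{eq:Nbounds},
\[
\ip{\cN,Bv}=\ip{\cN_{1}+\cN_{2},Bl}+O(\beta\fe).
\]
In the remaining pairing, split $\Phi=\Phi_{\leq10\Lambda}+\Phi_{>}$. By \eqref{eq:Nbounds} and $\omega\lesssim\Lambda^{2}$, the contribution of $\Phi_{>}$ is bounded by the last term of \eqref{eq:flux0} or \eqref{eq:flux1}. So we may replace $\Phi$ by $\Phi_{\leq10\Lambda}$. Then $Bl$ has spectrum in $|\xi|\leq22\Lambda$. It follows that $\ip{\cN_{1},Bl}=0$ and
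\[
\im\ip{\cN_{2},Bl}=\int(|h'|^{2}-|h|^{2})\,\cL\im(l\,\overline{Bl})\,dx.
\]
In the three cases, $\im(l\,\overline{Bl})$ equals $0$, $\partial_{j}(\Phi_{\leq10\Lambda}|l|^{2})$, and $-\nabla\cdot\im(\bar{l}\nabla l)$. The second bound in \eqref{eq:kernels} gives $|\cL\im(l\,\overline{Bl})|\lesssim\beta\omega$. This proves \eqref{eq:flux0}, \eqref{eq:flux1}, and $|\im\ip{\cN,\Delta v}|\lesssim\Lambda^{2}\fe$.

Finally, $\frac{d}{dt}E(v)=-2\im\ip{\cN,\Delta v+\Phi v}$ with $\Phi=\cL(|v|^{2})$. By Bernstein's inequality, $\|\Phi\|_{\infty}\lesssim\Lambda^{2}$. Also $\|\Phi_{>}\|_{2}\lesssim\||v|^{2}-|l|^{2}\|_{2}\lesssim\fe^{1/2}$. So \eqref{eq:flux2} follows from \eqref{eq:flux0}.
\end{proof}

\subsection{Step 2: Local smoothing with the mass density as weight}
Define the tempered weight $W\coloneqq\Lambda^{2}\ip{\Lambda\,\cdot}^{-2}*|v|^{2}$. By \eqref{eq:kernels}, $|v|^{2}+|\cL(|v|^{2})|\lesssim W$. Spacetime norms in this step and the next are taken over $I\times\R^{2}$.

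\begin{lemma}\label{lem:smooth}
Suppose that $X_{\Lambda}(I)\leq1$ and that $N/\Lambda$ is sufficiently large. Let $f\in C_{t}^{0}L_{x}^{2}$ have spectrum in $|\xi|\geq N$ and solve $(i\partial_{t}+\Delta)f=H_{1}+W^{1/2}H_{2}$. Then, for every $t_{0}\in I$,
\[
\|f\|_{L_{t}^{\infty}L_{x}^{2}\cap L_{t,x}^{4}}+\Big(\frac{N}{\Lambda}\Big)^{1/2}\|W^{1/2}f\|_{L_{t,x}^{2}}\lesssim\|f(t_{0})\|_{2}+\|H_{1}\|_{L_{t,x}^{4/3}}+\Big(\frac{\Lambda}{N}\Big)^{1/2}\|H_{2}\|_{L_{t,x}^{2}}.
\]
\end{lemma}
\begin{proof}
Choose four smooth Mikhlin symbols $p$, supported in the half-planes $\pm\xi_{j}\geq1/2$, whose sum is $1$ on $|\xi|\geq1$. The operators $p(D/N)$ are bounded on $L^{4/3}$ and on $W^{1/2}L^{2}$. So we may assume that $f$ and both forcing terms have spectrum in $\xi_{1}\geq N/2$. By applying $P_{\leq N'}$ and letting $N'\to\infty$, we may also assume that $f$ is smooth in $x$.

Let $z=x_{1}-s+i/\Lambda$ with $s\in\R$. Since $1/z$ has spectrum in $\xi_{1}\geq0$, the function $f/z$ has spectrum in $\xi_{1}\geq N/2$. Thus $\ip{D_{1}(f/z),f/z}\geq\frac{N}{2}\|f/z\|_{2}^{2}$. Expanding the derivative and using $|1/z|\leq\Lambda$, we obtain
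\begin{equation}\label{eq:Hardy}
\int\frac{\im(\bar{f}\partial_{1}f)}{\ip{\Lambda(x_{1}-s)}^{2}}\,dx\geq\Big(\frac{N}{2}-\Lambda\Big)\int\frac{|f|^{2}}{\ip{\Lambda(x_{1}-s)}^{2}}\,dx.
\end{equation}

Fix a nonzero Schwartz function $\varphi_{0}\geq0$ on $\R$ with spectrum in $[-1,1]$, and let $\vartheta=\varphi_{0}*\arctan$. Then $\vartheta$ is bounded, has spectrum in $[-1,1]$, and satisfies $\vartheta'(s)\sim\ip{s}^{-2}$. Set
\[
\Theta(t,x_{1})\coloneqq\int\vartheta(\Lambda(x_{1}-y_{1}))|v(t,y)|^{2}dy,\qquad W_{1}\coloneqq\Lambda\partial_{1}\Theta.
\]
Then $|\Theta|\lesssim1$ and $W\lesssim W_{1}$. Moreover, $W_{1}$ is a positive superposition of the weights in \eqref{eq:Hardy}.

We claim that $|\partial_{t}\Theta|\lesssim W_{1}+\fe(t)$. To see this, insert the identity $\partial_{t}|v|^{2}=-2\nabla\cdot\im(\bar{v}\nabla v)+2\im(\cN\bar{v})$. Since $v$ has spectrum in $|\xi|\leq200\Lambda$, we can bound $|v||\nabla v|$ by $\Lambda$ times an average of $|v|^{2}$ against a rapidly decaying kernel at scale $1/\Lambda$. So the first term contributes $O(W_{1})$. The second contributes $O(\fe)$ by \eqref{eq:flux0}, because $\Phi(y)=\vartheta(\Lambda(x_{1}-y_{1}))$ has $\Phi_{>}=0$.

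Write $H=H_{1}+W^{1/2}H_{2}$. By \eqref{eq:Hardy} and the claim,
\begin{align*}
\frac{d}{dt}\int\Theta|f|^{2}&=\frac{2}{\Lambda}\int W_{1}\im(\bar{f}\partial_{1}f)+\int\partial_{t}\Theta\,|f|^{2}+2\int\Theta\im(H\bar{f})\\
&\geq\Big(\frac{N}{\Lambda}-C\Big)\int W_{1}|f|^{2}-C\fe\|f\|_{2}^{2}-C\int|H||f|.
\end{align*}
Integrating over $I$ gives
\begin{equation}\label{eq:multiplier}
\frac{N}{\Lambda}\|W^{1/2}f\|_{L_{t,x}^{2}}^{2}\lesssim\|f\|_{L_{t}^{\infty}L_{x}^{2}}^{2}+\|H_{1}\|_{L_{t,x}^{4/3}}\|f\|_{L_{t,x}^{4}}+\|H_{2}\|_{L_{t,x}^{2}}\|W^{1/2}f\|_{L_{t,x}^{2}}.
\end{equation}
For free waves with spectrum in $\xi_{1}\geq N/2$, this says that $\|W^{1/2}e^{it\Delta}f_{0}\|_{L_{t,x}^{2}}\lesssim(\Lambda/N)^{1/2}\|f_{0}\|_{2}$. We compose the dual of this bound with the Strichartz estimate. Since the time exponents satisfy $2<4$, the Christ-Kiselev lemma \cite{CK} lets us pass to the Duhamel integral. This gives the asserted bound for $\|f\|_{L_{t}^{\infty}L_{x}^{2}\cap L_{t,x}^{4}}$. Substituting it into \eqref{eq:multiplier} completes the proof.
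\end{proof}

\subsection{Step 3: Propagation to higher frequencies}
\begin{prop}\label{prop:prop}
There are $\epsilon_{0},C_{1}>0$ such that, if $X_{\Lambda}(I)\leq\epsilon_{0}$, $N\geq C_{1}\Lambda$, and $t_{0}\in I$, then
\[
X_{N}(I)+\|u_{>N}\|_{L_{t}^{\infty}L_{x}^{2}}\lesssim\|u_{>\Lambda}(t_{0})\|_{2}+(\Lambda/N)^{100}X_{\Lambda}(I).
\]
\end{prop}
\begin{proof}
Write $X=X_{\Lambda}(I)$, and define
\[
Y_{N}\coloneqq\|u_{>N}\|_{L_{t,x}^{4}}+\|\omega^{1/2}u_{>N}\|_{L_{t,x}^{2}},\qquad Z_{N}\coloneqq\|u_{>N}\|_{L_{t}^{\infty}L_{x}^{2}\cap L_{t,x}^{4}}+\|W^{1/2}u_{>N}\|_{L_{t,x}^{2}}.
\]
Both are finite, and $Y_{N}\lesssim X$ for $N\geq2\Lambda$. For $N'\geq\Lambda$, we have $\omega_{N'}\lesssim W+\kappa_{N'}*|u-v|^{2}$, and the last term is $O(X^{2})$ in $L_{t,x}^{2}$. Hence $X_{N}(I)+Y_{N}\lesssim Z_{N}$.

Decompose $u=v+z_{1}+z_{2}$ with $z_{2}=u_{>N/8}$. Since $P_{>N}F(v+z_{1})=0$, we only need to consider the terms $\cL(f_{1}\bar{f}_{2})f_{3}$ with $f_{j}\in\{v,z_{1},z_{2}\}$ and at least one factor equal to $z_{2}$. If $f_{1},f_{2}$ are not both $v$, then $\|f_{1}\bar{f}_{2}\|_{L_{t,x}^{2}}\lesssim X$. If one of them is $z_{2}$, this norm is $O(Y_{N/8})$. There are three cases.
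\begin{itemize}
\item If $f_{3}=v$, the term has the form $W^{1/2}H_{2}$ with $\|H_{2}\|_{L_{t,x}^{2}}\lesssim Y_{N/8}$.
\item If $f_{3}\neq v$ and $f_{1},f_{2}$ are not both $v$, the term is $O(XY_{N/8})$ in $L_{t,x}^{4/3}$.
\item The remaining term is $Vz_{2}$, where $V=\cL(|v|^{2})$. We write $P_{>N}(Vz_{2})=Vu_{>N}-[P_{\leq N},V]z_{2}$. We use $|V|\lesssim W$ on the first part, and \eqref{eq:comm} with $w=\kappa_{\Lambda}*|v|^{2}\lesssim\min(W,\omega)$ on the second. The result has the form $W^{1/2}H_{2}$ with $\|H_{2}\|_{L_{t,x}^{2}}\lesssim Z_{N}+Y_{N/8}$.
\end{itemize}
Apply lemma \ref{lem:smooth} to $u_{>N}$ and absorb the term $(\Lambda/N)^{1/2}Z_{N}$. We obtain
\[
Y_{N}\lesssim Z_{N}\lesssim\|u_{>\Lambda}(t_{0})\|_{2}+\big(X+(\Lambda/N)^{1/2}\big)Y_{N/8}.
\]
For $\epsilon_{0}$ small and $C_{1}$ large, this gives $Y_{N}+Z_{N}\leq C\|u_{>\Lambda}(t_{0})\|_{2}+8^{-100}Y_{N/8}$ whenever $N\geq C_{1}\Lambda$. Iteration completes the proof.
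\end{proof}

\subsection{Step 4: Conclusion of proof}
\begin{proof}[Proof of theorem \ref{thm:LTSE}]
By \eqref{eq:loc} and $\|\omega_{N}\|_{L_{t,x}^{2}}\lesssim\|u\|_{L_{t,x}^{4}}^{2}$,
\begin{equation}\label{eq:single}
X_{N}(J_{n};\xi_{n})\to0\quad\text{as }N/N_{n}\to\infty,\text{ uniformly in }n.
\end{equation}
We choose $\theta$ small, then $\epsilon$ small, and then $C_{0}$ large.

Let $I$ be a block with at least two intervals, let $N\geq C_{0}K(I)$, and put $\Lambda=\theta N$. A greedy selection splits $I$ into $O(1/\theta)$ proper sub-blocks $I'$, each of which is a single interval or satisfies $C_{0}K(I')\leq\Lambda$. By \eqref{eq:lc}, $|\xi_{I'}-\xi_{I}|\leq CK(I)\leq\Lambda$. Hence $X_{4\Lambda}(I';\xi_{I})\lesssim X_{\Lambda}(I';\xi_{I'})$. Summing squares gives
\[
X_{4\Lambda}(I;\xi_{I})\lesssim\theta^{-1/2}X',\qquad X'\coloneqq\max_{I'}X_{\Lambda}(I';\xi_{I'}).
\]
If $X'\leq\epsilon$, proposition \ref{prop:prop} applies at frequency $4\Lambda$. For $\theta$ small, it yields
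\begin{equation}\label{eq:recursion}
X_{N}(I;\xi_{I})\leq C\|P_{\xi_{I},>4\Lambda}u(\min I)\|_{2}+\tfrac12X'.
\end{equation}

We now show that $X_{N}(I;\xi_{I})\leq\epsilon$ whenever $N\geq C_{0}K(I)$, by induction on the number of intervals in $I$. For a single interval, this is \eqref{eq:single}. In the inductive step, we have $\Lambda\geq\theta C_{0}N(I)$. So $X'\leq\epsilon$ by \eqref{eq:single} and the induction hypothesis, and the first term in \eqref{eq:recursion} is at most $\epsilon/2$ by \eqref{eq:loc}. This closes the induction.

Consequently $\mathcal{X}\leq\epsilon$. For $\Gamma\geq C_{0}/\theta$, all the sub-blocks satisfy $C_{0}K(I')\leq\Lambda$. Then \eqref{eq:single} and \eqref{eq:recursion} give $\mathcal{X}(\Gamma)\leq o(1)+\frac12\mathcal{X}(\theta\Gamma)$ as $\Gamma\to\infty$. As in \cite{Visan}, taking the limit superior finishes the proof.
\end{proof}

\section{Rigidity: Rapid frequency cascade}\label{sec:RFC}
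\begin{prop}\label{prop:RFC}
No admissible solution has $\sum_{n\geq0}N_{n}<\infty$.
\end{prop}
\begin{proof}
Suppose otherwise. Then $N_{n}\to0$, and $\xi_{n}$ converges to some $\xi_{\infty}$ by \eqref{eq:lc}. Fix $\Lambda$ large. Theorem \ref{thm:LTSE} gives $X_{\Lambda}([0,t_{n}])\leq\epsilon_{0}$ for all $n$, and \eqref{eq:loc} gives $\|u_{>\Lambda}(t_{n})\|_{2}\to0$. Apply proposition \ref{prop:prop} from the time $t_{n}$ and let $n\to\infty$. We find that $\sup_{t\geq0}\|u_{>N}(t)\|_{2}\lesssim(\Lambda/N)^{100}$, so $u$ is bounded in $H^{2}$ for $t\geq0$.

After a Galilean transformation, $\xi_{\infty}=0$. The $H^{2}$ bound and \eqref{eq:loc} then imply that $\|\nabla u(t_{n})\|_{2}\to0$. By conservation of energy, $E(u(0))=0$. By \eqref{eq:GN}, $u(0)\in G\cG$, which contradicts admissibility.
\end{proof}

\section{Rigidity: Quasi-soliton}\label{sec:QS}
The next proposition completes the proof of theorem \ref{thm:seq}.

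\begin{prop}\label{prop:QS}
No admissible solution has $\sum_{n\geq0}N_{n}=\infty$.
\end{prop}

\subsection{Preliminaries}
Suppose that $u$ is such a solution. There are $c,\eta>0$ with the following property. Let $t\in J_{n}$, let $\psi\in H^{1}$ have mass at most $M_{c}$, and suppose that $\|\psi-gu(t)\|_{2}\leq\eta$ for some $g\in G$ with $\lambda=1$. Then
\begin{equation}\label{eq:coercive}
\cP(\psi)\leq2(1-c)\|\nabla\psi\|_{2}^{2},\qquad\|\nabla\psi\|_{2}^{2}\geq cN_{n}^{2}.
\end{equation}
If the first inequality failed for all $c$ and $\eta$, then \eqref{eq:GN} would force $M_{c}=M_{*}$, and lemma \ref{lem:GS}(i) would contradict admissibility. The second holds because a fixed fraction of the mass of $\psi$ lies in a ball of radius $O(1/N_{n})$.

We choose a large $R$, then a large integer $\ell$, and then let $n_{1}\to\infty$. Put $I=[0,t_{n_{1}}]$ and $K=K(I)$. Take $\Lambda=CK$, with $C\geq C_{0}$ so large that $|\xi_{n}|\leq\Lambda$ for $0\leq n\leq n_{1}$. We use the notation \eqref{eq:setup}. Since $K\to\infty$ and $N_{n}\leq1$, theorem \ref{thm:LTSE} gives
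\begin{equation}\label{eq:esmall}
\int_{I}\fe\,dt=o(1).
\end{equation}
Also, by \eqref{eq:loc}, $u-v\to0$ in $L_{t}^{\infty}L_{x}^{2}\cap L_{t,x}^{4}$ on each $J_{n}\subset I$, uniformly in $n$.

\subsection{Construction of the Morawetz functional}
We first smooth the scale, using a variant of the algorithm in \cite{Dod15}. A \emph{window} is a set of $\ell$ consecutive integers in $[0,n_{1}]$. Let $\tilde{N}_{n}$ be the largest value of $\min_{k\in U}N_{k}$ over the windows $U$ containing $n$. By \eqref{eq:lc}, $N_{n}\lesssim_{\ell}\tilde{N}_{n}\leq N_{n}$. Every superlevel set of $\tilde{N}$ is a union of windows, so the layer cake formula gives
\begin{equation}\label{eq:TV}
\sum_{n<n_{1}}|\tilde{N}_{n+1}-\tilde{N}_{n}|\leq\frac{2}{\ell}\tilde{K},\qquad\tilde{K}\coloneqq\sum_{0\leq n\leq n_{1}}\tilde{N}_{n}\gtrsim_{\ell}K.
\end{equation}
If $\tilde{N}_{n}<\tilde{N}_{n+1}$, an optimal window for $n+1$ must start at $n+1$. Shifting it one step to the left shows that $\tilde{N}_{n}=N_{n}$. The case $\tilde{N}_{n}>\tilde{N}_{n+1}$ is symmetric. Thus $\tilde{N}_{n}\sim\tilde{N}_{n+1}\sim N_{n}$ whenever $\tilde{N}_{n}\neq\tilde{N}_{n+1}$, with constants independent of $\ell$.

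Define $\tilde{N}(t)$ by linear interpolation of the values $\tilde{N}(t_{n})=\tilde{N}_{n}$, and put $r(t)=R/\tilde{N}(t)$. By the last observation, \eqref{eq:lc}, and \eqref{eq:TV},
\begin{equation}\label{eq:rprime}
r\sim R/\tilde{N}_{n}\ \text{ on }J_{n},\qquad\int_{I}\frac{(r')^{2}}{r}\,dt=R\int_{I}\frac{(\tilde{N}')^{2}}{\tilde{N}^{3}}\,dt\lesssim\frac{R}{\ell}\tilde{K}.
\end{equation}

Next, we choose spatial and frequency centers $y(t)$ and $\zeta(t)$ by requiring that
\begin{equation}\label{eq:centers}
\int\nabla a(x/r)|\tilde{v}|^{2}dx=0,\qquad\int\nabla^{2}a(x/r)\im(\bar{\tilde{v}}\nabla\tilde{v})\,dx=0,\qquad\tilde{v}(x)\coloneqq e^{-ix\cdot\zeta}v(t,x+y).
\end{equation}
To see that this is possible, let $t\in J_{n}$ and $|y-y_{n}(t)|\leq r/8$. By \eqref{eq:loc}, for $R$ and $n_{1}$ large, the first integral is close to $M_{c}(y_{n}(t)-y)/r$, and the matrix $\int\nabla^{2}a(x/r)|\tilde{v}|^{2}$ is close to $M_{c}\,\mathrm{Id}$. So the first integral has a nondegenerate zero in this disc. It has no other zero in $\R^{2}$, because it is the gradient of a concave function of $y$. By the implicit function theorem, $y(t)$ is absolutely continuous. The second condition is an invertible linear system for $\zeta$, and $|\zeta|\lesssim\|\nabla v\|_{2}\lesssim\Lambda$.

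With $\Phi(t,x)\coloneqq\nabla a((x-y(t))/r(t))$, define
\[
\cM(t)\coloneqq\int\Phi\cdot\im(\bar{v}\nabla v)\,dx.
\]
By the first condition in \eqref{eq:centers}, we may replace $\nabla$ by $\nabla-i\xi$ for any $\xi\in\R^{2}$. Taking $\xi=\xi_{n}$ and using \eqref{eq:loc}, we get $\sup_{I}|\cM|=o(K)$.

\subsection{Conclusion of proof}
To differentiate $\cM$ at a given time, we take $\xi$ to be the value of $\zeta$ at that time. The terms containing $y'-2\zeta$ vanish by the second condition in \eqref{eq:centers}. So \eqref{eq:virial} and Galilean invariance give
\[
\cM'=\frac{\cD_{r}(\tilde{v})}{r}-\frac{r'}{r}\int\nabla^{2}a\Big(\frac{x}{r}\Big)\frac{x}{r}\cdot\im(\bar{\tilde{v}}\nabla\tilde{v})\,dx+\im\ip{\cN,(\Phi\cdot D+D\cdot\Phi-2\zeta\cdot\Phi)v}.
\]
We estimate the three terms, writing $\cK=\cK_{r}(\tilde{v})$ and $\tau=\tau_{r}(\tilde{v})$.

For $R$ and $n_{1}$ large, \eqref{eq:coercive} applies to $\psi=\chi_{r}\tilde{v}$. By lemma \ref{lem:virial},
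\[
\cD_{r}(\tilde{v})\geq2c\cK-C\tau,\qquad\cK\geq cN_{n}^{2}-C\tau.
\]
Since $\nabla^{2}a\geq0$ and $\nabla^{2}a(x)x=0$ for $|x|\geq2$, Cauchy-Schwarz bounds the second term by
\[
C\frac{|r'|}{r}\cK^{1/2}\leq\frac{c\cK}{r}+C\frac{(r')^{2}}{r}.
\]
For the third term, note that $\Lambda\|\Phi_{>}\|_{2}+\|\nabla\Phi_{>}\|_{2}\lesssim\Lambda^{-2}\|\nabla^{3}\Phi\|_{2}\lesssim(\Lambda r)^{-2}$ and $\Lambda r\geq1$. By lemma \ref{lem:flux}, this term is $O(\Lambda\fe+r^{-2}\fe^{1/2})=O(\Lambda\fe+r^{-3})$. Therefore, on $J_{n}$,
\[
\cM'\geq\frac{c^{2}N_{n}^{2}-C(\tau+r^{-2})}{r}-C\frac{(r')^{2}}{r}-C\Lambda\fe.
\]
By \eqref{eq:lc} and \eqref{eq:loc}, $\int_{J_{n}}(\tau+r^{-2})\,dt$ is as small as we like when $R$ and $n_{1}$ are large, uniformly in $n$ and $\ell$. Integrating and using \eqref{eq:esmall} and \eqref{eq:rprime}, we obtain for some $c'>0$ that
\[
\Big(\frac{c'}{R}-\frac{CR}{\ell}\Big)\tilde{K}\leq o(K).
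\]
For $\ell\gg R^{2}$, this contradicts \eqref{eq:TV}. Proposition \ref{prop:QS} and theorem \ref{thm:seq} follow. \qed

\section{Rigidity: Solutions near the ground states}\label{sec:near}
From now on $M_{*}<\infty$, and all solutions have mass at most $M_{*}$. The constant $\eta_{0}>0$ is sufficiently small depending on $m$.

\subsection{Modulation}
An $L^{2}$ function need not have a momentum or a variance, so we linearize these quantities about a Schwartz function. For $q\in\cS$, $f\in L^{2}$, and $\Omega\in\{1,x_{j},D_{j},|x|^{2},\sA\}$, put
\[
[\Omega]_{q}(f)\coloneqq\ip{\Omega q,q}+2\re\ip{\Omega q,f-q}.
\]
If $p,q$ are bounded in $\cS$ and lie within $O(\sd)$ of $f$ in $L^{2}$, interpolation gives $\|\Omega(q-p)\|_{2}\lesssim\sd^{1/2}$. Hence
\begin{equation}\label{eq:change}
[\Omega]_{q}(f)-[\Omega]_{p}(f)=\re\ip{\Omega(q-p),2f-q-p}=O(\sd^{3/2}).
\end{equation}

\begin{mydef}[Normalized pair]
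Let $\sd=\sd(f)$ be small. The pair $(f,q)$ is \emph{normalized} if $q$ lies in a fixed bounded subset of $\cS$, and
\begin{gather}
M(q)=M_{*},\qquad\|f-q\|_{2}\lesssim\sd,\qquad E(q)\lesssim\sd^{2},\label{eq:norm1}\\
[x]_{q}(f)=[D]_{q}(f)=0,\qquad[|x|^{2}]_{q}(f)=1.\label{eq:norm2}
\end{gather}
\end{mydef}

Every $f$ of small defect belongs to a normalized pair after we apply an element of $G$. Indeed, lemma \ref{lem:GS}(iii) gives \eqref{eq:norm1}. Since $E(e^{i\zeta\cdot x}q)$ and $E(e^{is|x|^{2}}q)$ are nonnegative quadratic polynomials in $\zeta$ and $s$, \eqref{eq:norm1} implies
\begin{equation}\label{eq:Banica}
|\ip{Dq,q}|+|\ip{\sA q,q}|\lesssim\sd.
\end{equation}
So we can achieve \eqref{eq:norm2} by applying to both functions a bounded translation, a Galilean boost of size $O(\sd)$, and a bounded dilation. These preserve \eqref{eq:norm1}. By compactness, there is $Q\in\cG$ such that, with $\sigma=\sigma(Q)$,
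\begin{equation}\label{eq:closeQ}
\|q-\sigma Q(\sigma\,\cdot)\|_{H^{1}}=o(1)\qquad\text{as }\sd\to0.
\end{equation}

For $q$ bounded in $\cS$ with $M(q)=M_{*}$ and $E(q)\lesssim\sd^{2}$, the definition of $\cJ$ gives
\begin{equation}\label{eq:Eprime}
M_{*}E'(q)h=\cJ'(q)h+\|\nabla q\|_{2}^{2}\big(M_{*}-M(q+h)+\|h\|_{2}^{2}\big).
\end{equation}
By \eqref{eq:gradJ}, $\cJ'(q)$ is $O(\sd)$ in $H^{-1}$, and hence $O(\sd^{1/2})$ in $L^{2}$. For $\|h\|_{H^{1}}\leq1$, the terms of $\cP(q+h)$ which are at least quadratic in $h$ are $O(\|h\|_{4}^{2})$. Therefore
\begin{equation}\label{eq:Eexp}
E(q+h)=\|\nabla h\|_{2}^{2}+\frac{\|\nabla q\|_{2}^{2}}{M_{*}}\big(M_{*}-M(q+h)\big)+O\big(\sd^{2}+(\sd+\|h\|_{2})\|h\|_{H^{1}}\big).
\end{equation}

\begin{lemma}[One step]\label{lem:step}
Let $u$ and $q$ be solutions such that $(u(0),q(0))$ is normalized and $\sd=\sd(u(0))\leq\eta_{0}$. Write $\eps=u-q$, $[\Omega](t)=[\Omega]_{q(t)}(u(t))$, and $A=[\sA](0)$. Then $A=O(\sd)$, and the following hold for $0\leq t\leq1$.
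\begin{enumerate}[(i)]
\item $q(t)$ is bounded in $\cS$, $\|\eps\|_{(L_{t}^{\infty}L_{x}^{2}\cap L_{t}^{3}L_{x}^{6})([0,1]\times\R^{2})}\lesssim\sd$, and $\sd(u(t))\sim\sd$.
\item $[x](t)$ and $[D](t)$ are $O(\sd^{2})$, $[\sA](t)=A+O(\sd^{3/2})$, and $[|x|^{2}](t)=1+4At+O(\sd^{3/2})$.
\item If $(g^{-1}u(t),p)$ is normalized, then the parameters of $g$ satisfy $|y|+|\xi|\lesssim\sd^{3/2}$ and $\lambda^{2}=1+4At+O(\sd^{3/2})$.
\end{enumerate}
\end{lemma}
\begin{proof}
The bound on $A$ follows from \eqref{eq:Banica}. By \eqref{eq:closeQ} and lemma \ref{lem:local}, both solutions stay close to the soliton $e^{i\sigma^{2}t}\sigma Q(\sigma x)$ for $|t|\leq2$. This gives the bounds on $q$ and $\eps$ there. Since $q$ conserves mass and energy, \eqref{eq:defect} gives $\sd(u(t))\lesssim\sd$ for $|t|\leq2$.

For $f\in\cS$, let $\mathcal{V}_{\Omega}(f)=\ip{i[-\Delta,\Omega]f,f}+2\im\ip{F(f),\Omega f}$. For $\Omega=D_{j},x_{j},\sA,|x|^{2}$, this equals $0$, $2\ip{D_{j}f,f}$, $2E(f)$, and $4\ip{\sA f,f}$, respectively. The equations for $q$ and $\eps$ give
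\[
\frac{d}{dt}[\Omega]=\mathcal{V}_{\Omega}(q)+\mathcal{V}_{\Omega}'(q)\eps+2\im\ip{F(u)-F(q)-F'(q)\eps,\Omega q}.
\]
The last term is $O(\sd^{2})$ in $L_{t}^{1}$. By \eqref{eq:Eprime} and $M_{*}-M(u)\leq\sd^{2}$, we have $E(q)+E'(q)\eps=O(\sd^{3/2})$. Integrating the four identities in order proves (ii).

In (iii), $g$ is bounded by properness, so \eqref{eq:change} applies to $q(t)$ and $gp$. By \eqref{eq:norm2}, the moments $[x]$, $[D]$, $[|x|^{2}]$ of $u(t)$ relative to $gp$ are $y[1]$, $\xi[1]$, and $\lambda^{2}+|y|^{2}[1]$, where $[1]=M_{*}+O(\sd)$. Comparing with (ii) proves (iii).

In particular, $\lambda=1+O(\sd)$. Applying the upper bound for the defect backward in time from the pair $(g^{-1}u(t),p)$ gives $\sd\lesssim\sd(u(t))$, which completes (i).
\end{proof}

Suppose now that $\sd(u(t))\leq\eta_{0}$ on an interval $I$ with left endpoint $t_{0}\in I$. We define a \emph{chain} as follows, reusing some letters from section \ref{sec:MMB}. Given $t_{n}\in I$, write $u(t_{n})=g_{n}f_{n}$, where $(f_{n},q_{n})$ is normalized and $g_{n}$ has parameters $\lambda_{n},\xi_{n}$. Put
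\[
t_{n+1}=t_{n}+\lambda_{n}^{2},\qquad J_{n}=[t_{n},t_{n+1}],\qquad\sd_{n}=\sd(f_{n}),\qquad A_{n}=[\sA]_{q_{n}}(f_{n}).
\]
Let $Q_{n}$ be given by \eqref{eq:closeQ}, and put $\sigma_{n}=\sigma(Q_{n})$. By lemma \ref{lem:step} and stability,
\begin{equation}\label{eq:chain}
\frac{\lambda_{n+1}^{2}}{\lambda_{n}^{2}}=1+4A_{n}+O(\sd_{n}^{3/2}),\qquad|\xi_{n+1}-\xi_{n}|\lesssim\frac{\sd_{n}^{3/2}}{\lambda_{n}},\qquad S_{J_{n}}(u)=\nu(Q_{n})\sigma_{n}^{2}+o(1),
\end{equation}
where $o(1)\to0$ as $\sd_{n}\to0$. In particular, $S_{J_{n}}(u)\sim1$.

\subsection{The Riccati inequality}
Given $0<\eta\leq\eta_{0}$, we set, in this subsection,
\[
N=\eta^{-1/100},\qquad R=N^{4},\qquad\sP=P_{\leq N},\qquad B=\sP B_{R}\sP,\qquad\cM_{n}=\ip{Bf_{n},f_{n}}.
\]
The operator $B$ is self-adjoint on $L^{2}$, with norm $O(N^{5})$. The next proposition is the rigorous form of \eqref{eq:heur}.

\begin{prop}\label{prop:Riccati}
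Let $\delta=M_{*}-M(u)$, and suppose that $\sd_{n}\leq\eta$. Then
\begin{gather}
|\cM_{n}-A_{n}|\lesssim\eta^{-1/20}\sd_{n}^{2}+\eta^{10},\label{eq:MA}\\
\cM_{n+1}-\cM_{n}+\eta^{10}\geq\max\big\{c\,\sd_{n}^{2},\ (2-o(1))(\cM_{n}^{2}+\delta\sigma_{n}^{2})\big\}.\label{eq:Riccati}
\end{gather}
Here $c>0$ depends only on $m$, and $o(1)\to0$ as $\eta\to0$, uniformly in $u$ and $n$.
\end{prop}
\begin{proof}
By symmetry, we may assume that $(u(0),q(0))=(f_{n},q_{n})$. We use the notation of lemma \ref{lem:step} and put $\sd_{*}=\sd+\eta^{10}$. Call a quantity \emph{negligible} if it is $O(\eta^{100})$. Since $q(t)$ is bounded in $\cS$, its tails at frequencies $\gtrsim N$ or at distances $\gtrsim R$ are negligible in every Schwartz seminorm. In particular, $(B-\sA)q$ is negligible, so
\begin{equation}\label{eq:Bexp}
\ip{Bu,u}=[\sA]+\ip{B\eps,\eps}+O(\eta^{100}).
\end{equation}
This proves \eqref{eq:MA}.

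Define $\psi=\chi_{R}\sP u$, $h=\psi-q$, and $\mathcal{E}=\int_{0}^{1}E(\psi(t))\,dt$. Then $h-\chi_{R}\sP\eps$ is negligible, and so
\begin{equation}\label{eq:h}
\|h\|_{2}\lesssim\sd_{*},\qquad\|\nabla h\|_{2}\lesssim N\sd_{*},\qquad\|xh\|_{2}\lesssim R\sd_{*}.
\end{equation}
All three bounds are $o(1)$.

\medskip\noindent\textbf{Lower bounds for the energy.}
Since $(1-s)^{2}\leq1-s^{2}$ on $[0,1]$, applying the two cutoffs in turn gives $\|u-\psi\|_{2}^{2}\leq2(M(u)-M(\psi))$. Also $\|\nabla\psi\|_{2}\sim1$, so \eqref{eq:GN} gives $M_{*}-M(\psi)\lesssim E(\psi)$. By \eqref{eq:defect} and lemma \ref{lem:step}(i), it follows that $\sd^{2}\lesssim E(\psi(t))$. The mass term in \eqref{eq:Eexp} is nonnegative. We conclude that
\begin{equation}\label{eq:coerce2}
\sd_{*}^{2}\lesssim\mathcal{E}+\eta^{20},\qquad\int_{0}^{1}\|\nabla h\|_{2}^{2}\,dt\lesssim\mathcal{E}+\sd_{*}^{2}.
\end{equation}

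We also need a sharp bound. By the definition of $M_{*}$, every $f\in H^{1}$ with $M(f)\leq M_{*}-\delta$ satisfies $E(f)\geq\frac{\delta}{2M_{*}}\cP(f)$. Apply this to $f=e^{-is|x|^{2}/2}\psi$ and optimize in $s$. The result is
\[
E(\psi)\geq\frac{\ip{\sA\psi,\psi}^{2}}{\|x\psi\|_{2}^{2}}+\frac{\delta}{2M_{*}}\cP(\psi).
\]
By \eqref{eq:h}, \eqref{eq:closeQ}, and lemma \ref{lem:step}, we have $\|x\psi\|_{2}^{2}=1+o(1)$ and $\cP(\psi)=2M_{*}\sigma_{n}^{2}+o(1)$. Moreover, $\ip{\sA\psi,\psi}=[\sA]+O(N^{5}\sd_{*}^{2})=\cM_{n}+o(\sd_{*})$. Since $|\cM_{n}|\lesssim\sd_{*}$ and $\delta\leq\sd^{2}$, we get
\begin{equation}\label{eq:sharpE}
\mathcal{E}\geq\cM_{n}^{2}+\delta\sigma_{n}^{2}-o(\sd_{*}^{2}).
\end{equation}

\medskip\noindent\textbf{The main term.}
We have $\int_{0}^{1}\tau_{R}(\sP u)\,dt\lesssim R^{-2}\sd_{*}^{2}+\sd_{*}^{4}$. Put $\cN=\sP F(u)-F(\sP u)$. By \eqref{eq:virial} and lemma \ref{lem:virial},
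\begin{equation}\label{eq:mainterm}
\ip{Bu(1),u(1)}-\cM_{n}\geq2\mathcal{E}-o(\sd_{*}^{2})-2\int_{0}^{1}|\ip{\cN,B_{R}\sP u}|\,dt.
\end{equation}

\medskip\noindent\textbf{The frequency truncation error.}
Let $\tilde{q}=q_{\leq N/100}$ and $\tilde{\eps}=u-\tilde{q}$. Then $\tilde{\eps}$ is $O(\sd_{*})$ in $L_{t}^{\infty}L_{x}^{2}\cap L_{t,x}^{4}$, and $\sP u=\tilde{q}+\sP\tilde{\eps}$. Put $z=\tilde{\eps}_{>N/8}=u_{>N/8}$. Since $F(u)-F(q)$ is $O(\sd)$ in $L_{t}^{1}L_{x}^{2}$, Duhamel's formula and \eqref{eq:Kato} give
\begin{equation}\label{eq:z}
\|\ip{x}^{-3/4}z\|_{L^{2}([0,1]\times\R^{2})}\lesssim N^{-1/2}\sd_{*}.
\end{equation}
Expand $\cN$ by writing $u=\tilde{q}+\tilde{\eps}_{\leq N/8}+z$. The terms with no factor of $z$ cancel. We sort the remaining terms of $\ip{\cN,B_{R}\tilde{q}+B_{R}\sP\tilde{\eps}}$ by their degree in $\tilde{\eps}$, counting $z$ as one such factor. Note that $\tilde{q}$ and $B_{R}\tilde{q}$ are bounded in $\cS$.
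\begin{itemize}
\item The terms of degree one pair $B_{R}\tilde{q}$ with a function whose spectrum lies in $|\xi|\geq N/20$. They are negligible.
\item The terms of degree at least three have time integral $O(N^{5}\sd_{*}^{3})=o(\sd_{*}^{2})$, by H\"older's inequality in $L_{t,x}^{4}$.
\item Each term of degree two has the form $\int\cL(f_{1}\bar{f}_{2})f_{3}\bar{f}_{4}$, where two factors are bounded in $\cS$ and one is $z$ or $\sP z$. If the Schwartz factors are on opposite sides of $\cL$, we use its $L^{2}$ boundedness. If they are on the same side, we use that $|\cL\varrho|\lesssim\ip{x}^{-2}$ for $\varrho$ bounded in $\cS$. In both cases the term is at most a constant times
\[
\|\ip{x}^{-3/4}z\|_{2}\big(\sd_{*}+\|\ip{x}^{-5/4}B_{R}\sP\tilde{\eps}\|_{2}\big).
\]
We have $|b_{R}|\lesssim|x|$, and $\sP\tilde{\eps}-h$ is negligible on $|x|\leq R/2$. Hence
\[
\|\ip{x}^{-5/4}B_{R}\sP\tilde{\eps}\|_{2}\lesssim\sd_{*}+\|\nabla h\|_{2}+R^{-1/4}N\sd_{*}\lesssim\sd_{*}+\|\nabla h\|_{2}.
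\]
By \eqref{eq:z} and \eqref{eq:coerce2}, the time integral is $O(N^{-1/2}(\mathcal{E}+\sd_{*}^{2}))$.
\end{itemize}
So the integral in \eqref{eq:mainterm} is $o(\mathcal{E}+\sd_{*}^{2})$.

\medskip\noindent\textbf{The change of frame.}
We have $f_{n+1}=g^{-1}u(1)$, with $g$ as in lemma \ref{lem:step}(iii). Conjugation by $g$ replaces $x$ by $(x-y)/\lambda$ and $D$ by $\lambda(D-\xi)$. Since $|y|+|\xi|+|\lambda-1|\lesssim\sd$ and $|x\cdot\nabla b_{R}|\lesssim R$, the operator $gBg^{-1}-B$ has norm $O(N^{5}\sd)$. Moreover, $g\sA g^{-1}-\sA=-y\cdot D-\xi\cdot x+y\cdot\xi$. Expanding as in \eqref{eq:Bexp} at $t=1$ and using lemma \ref{lem:step}, we get
\[
\cM_{n+1}-\ip{Bu(1),u(1)}=-y\cdot[D]-\xi\cdot[x]+(y\cdot\xi)[1]+O(N^{5}\sd^{3}+\eta^{100})=o(\sd_{*}^{2}).
\]

\medskip\noindent\textbf{Bookkeeping.}
We have shown that $\cM_{n+1}-\cM_{n}\geq2\mathcal{E}-o(\mathcal{E}+\sd_{*}^{2})$. Together with \eqref{eq:coerce2} and \eqref{eq:sharpE}, this gives \eqref{eq:Riccati}.
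\end{proof}

\subsection{Decay of the defect}
Suppose that $\sd_{n}\leq\eta$ for $n_{1}\leq n\leq n_{2}$, where $n_{2}=\infty$ is allowed. In this range $|\cM_{n}|\lesssim\eta$, and we claim that
\begin{equation}\label{eq:Mbounds}
-C\Big(\frac{1}{n-n_{1}+1}+\eta^{5}\Big)\leq\cM_{n}\leq C\Big(\frac{1}{n_{2}-n+1}+\eta^{5}\Big).
\end{equation}
By \eqref{eq:Riccati}, we always have $\cM_{k+1}\geq\cM_{k}-\eta^{10}$, and $\cM_{k+1}\geq\cM_{k}+\cM_{k}^{2}$ when $|\cM_{k}|\geq2\eta^{5}$. If $\cM_{n}\geq3\eta^{5}$, then $1/\cM_{k}$ stays positive and decreases by at least $1/2$ at each later step. This gives the upper bound. If $\cM_{n}\leq-3\eta^{5}$, the same holds for $1/|\cM_{k}|$ as $k$ decreases. This gives the lower bound.

\begin{lemma}\label{lem:decay}
Let a chain have $t_{n}\in I$ for $0\leq n\leq n_{+}$, where $n_{+}\leq\infty$. Then
\[
\sd_{n}\lesssim\big(1+\min(n,n_{+}-n)\big)^{-1/2}.
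\]
\end{lemma}
\begin{proof}
Suppose that $\sd_{n}\leq\eta$ on $[n_{1},n_{2}]$. By \eqref{eq:Riccati} and \eqref{eq:Mbounds}, we have $\sd_{n}^{2}\lesssim\ell^{-1}+\eta^{5}$ at distance at least $\ell\geq1$ from both ends. So $\sd_{n}\leq\eta/2$ once we discard $C\eta^{-2}$ indices at each end. Start from $\eta=\eta_{0}$ and repeat. After $j$ rounds, we have discarded $O(4^{j})$ indices, and $\sd_{n}\leq2^{-j}\eta_{0}$ on the rest.
\end{proof}

\subsection{Classification near the ground states}
\begin{prop}\label{prop:localclass}
Suppose that $\sd(u(t))\leq\eta_{0}$ for all $t\in[t_{0},T_{+})$. If $T_{+}=\infty$, then $u=T_{g}u_{Q}$ for some $g\in G$ and $Q\in\cG$. If $T_{+}<\infty$, then $u(\cdot+T_{+})=T_{g}u_{Q}^{\sharp}$ for some $g\in G$ and $Q\in\cG$.
\end{prop}
\begin{proof}
The chain is infinite, and $t_{n}\to T_{+}$ because $S_{J_{n}}(u)\sim1$. By lemma \ref{lem:decay}, $\sd_{n}\lesssim n^{-1/2}$. In particular, $M(u)=M_{*}$.

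\medskip\noindent\textbf{Control of the parameters.}
For large $k$, apply \eqref{eq:Mbounds} on $[k,\infty)$ with $\eta=Ck^{-1/2}$. We get $-C/k\leq\cM_{n}\leq Ck^{-5/2}$ for $n\geq2k$. Summing \eqref{eq:Riccati}, and then using H\"older's inequality and \eqref{eq:MA}, we obtain
\begin{equation}\label{eq:dyadic}
\sum_{2k\leq n\leq4k}\sd_{n}^{2}\lesssim k^{-1},\qquad\sum_{2k\leq n\leq4k}\big(\sd_{n}^{3/2}+\max(A_{n},0)\big)\lesssim k^{-1/2}.
\end{equation}
These bounds are summable over dyadic $k$. So \eqref{eq:chain} gives
\begin{equation}\label{eq:monotone}
\lambda_{j}^{-1}+|\xi_{j}-\xi_{n}|\lesssim\lambda_{n}^{-1}\qquad(j\leq n).
\end{equation}

\medskip\noindent\textbf{The case $T_{+}=\infty$.}
Here $\sum\lambda_{n}^{2}=\infty$, so $\lambda_{k}\geq k^{-2/3}$ for infinitely many $k$. For each such $k$, \eqref{eq:dyadic} provides $n\in[k/3,k]$ with $\sd_{n}\lesssim1/n$. By \eqref{eq:monotone}, we thus have a sequence $n\to\infty$ along which
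\[
\sd_{n}\lesssim n^{-1},\qquad n^{-2/3}\lesssim\lambda_{n}\lesssim\lambda_{0}.
\]
Fix $n_{0}$ large and take $n$ in this sequence. Apply the Galilean transformation which makes $\xi_{n}=0$. Put
\[
I=[t_{n_{0}},t_{n}],\qquad\Lambda=n^{7/10},\qquad N=n^{4/5},\qquad v=P_{\leq100N}u.
\]
For $j\leq n$, we have $\lambda_{j}^{-1}+|\xi_{j}|\lesssim n^{2/3}$. So the Schwartz solution which approximates $u$ on $J_{j}$ contributes $O(n^{-10})$ above frequency $\Lambda$. By lemma \ref{lem:step}(i) and \eqref{eq:dyadic},
\[
X_{\Lambda}(I)^{2}\leq C\sum_{n_{0}\leq j<n}(\sd_{j}^{2}+n^{-20})\leq\epsilon_{0}^{2},\qquad\|u_{>\Lambda}(t_{n})\|_{2}\lesssim n^{-1}.
\]
Proposition \ref{prop:prop} gives $X_{N}(I)+\|u_{>N}\|_{L_{t}^{\infty}L_{x}^{2}(I\times\R^{2})}\lesssim n^{-1}$. By \eqref{eq:flux2} at frequency $N$,
\[
|E(v(t_{n}))-E(v(t_{n_{0}}))|\lesssim N^{2}n^{-2}=n^{-2/5}.
\]
Write $g_{n}^{-1}v(t_{n})=q_{n}+h$. Then $\|h\|_{H^{1}}\lesssim N\lambda_{n}/n$ and $M_{*}-M(v(t_{n}))\lesssim n^{-2}$. Since $N\lambda_{n}\geq1$, \eqref{eq:Eexp} gives $E(v(t_{n}))=\lambda_{n}^{-2}E(q_{n}+h)\lesssim N^{2}n^{-2}$. Hence $E(v(t_{n_{0}}))\to0$ along the sequence.

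We also have $\|u(t_{n_{0}})-v(t_{n_{0}})\|_{2}\to0$. Up to translation, $|u(t_{n_{0}})|$ does not depend on $n$, so $\|\nabla v(t_{n_{0}})\|_{2}$ is bounded below. By \eqref{eq:defect}, $\sd(u(t_{n_{0}}))=0$. Thus $u(t_{n_{0}})\in G\cG$, and uniqueness of solutions finishes this case.

\medskip\noindent\textbf{The case $T_{+}<\infty$.}
Assume that $T_{+}=0$, and let $\tilde{u}$ be the transform \eqref{eq:pc} of $u$. It exists for all large positive times, and $\tilde{u}(-1/t)$ is a dilate of $e^{i|x|^{2}/4|t|}u(t)$.

For $t\in J_{n}$, we have $u(t)=gf$, where $g$ has scale $\lambda_{n}$ and $f$ lies within $O(\sd_{n})$ of a fixed bounded subset of $\cS$. Expanding the quadratic phase about the center of $g$ gives
\[
e^{i|x|^{2}/4|t|}gf=g'\big(e^{i\lambda_{n}^{2}|x|^{2}/4|t|}f\big)\qquad\text{for some }g'\in G.
\]
Since $\lambda_{k+1}/\lambda_{k}\to1$, we have $|t|/\lambda_{n}^{2}\geq\sum_{k>n}\lambda_{k}^{2}/\lambda_{n}^{2}\to\infty$. Therefore $\sd(\tilde{u}(s))\to0$ as $s\to\infty$. By the previous case, $\tilde{u}$ is a soliton. Applying \eqref{eq:pc} again completes the proof.
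\end{proof}

\section{Proofs of the main results}\label{sec:proofs}
\subsection{Classification}
\begin{prop}\label{prop:middle}
We have $\cC=G\cG$. Consequently, there is $S_{0}<\infty$ such that
\begin{equation}\label{eq:middle}
M(u)\leq M_{*}\quad\text{and}\quad\min\big(S_{\leq t}(u),S_{\geq t}(u)\big)\geq S_{0}\qquad\Longrightarrow\qquad\sd(u(t))\leq\eta_{0}.
\end{equation}
\end{prop}
\begin{proof}
By theorem \ref{thm:seq}, $M_{c}=M_{*}$, so $G\cG\subset\cC$. Suppose that $u(0)\in\cC$ and $\sd(u(0))>0$. Fix $0<\eta<\min(\eta_{0},\sd(u(0)))$. By theorem \ref{thm:seq}, there are times $\tau_{j}$ with $\sd(u(\tau_{j}))\to0$. After reversing time if necessary, we may assume that $\tau_{j}>0$.

Let $s_{j}$ be the last time before $\tau_{j}$ at which the defect equals $\eta$. Along a chain starting at $s_{j}$, each step has scattering size $\sim1$ and changes the defect by a bounded factor. Hence $S_{[s_{j},\tau_{j}]}(u)\to\infty$. Along a subsequence, $u(s_{j})$ converges modulo $G$ to some $f\in\cC$ with $\sd(f)=\eta$. By stability, the solution with datum $f$ has defect at most $\eta$ throughout its forward lifespan. So proposition \ref{prop:localclass} applies to it. But $u_{Q}$ has defect zero, and $u_{Q}^{\sharp}$ does not blow up backward. This contradiction shows that $\cC=G\cG$.

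If \eqref{eq:middle} failed for every $S_{0}$, proposition \ref{prop:PS} would produce an element of $\cC$ with defect at least $\eta_{0}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:class}]
The first assertion is the equality $M_{c}=M_{*}$. Let $M(u)=M_{*}<\infty$. If $u$ does not blow up forward, it scatters forward. Otherwise, \eqref{eq:middle} gives $\sd(u(t))\leq\eta_{0}$ for all $t$ near $T_{+}$, and proposition \ref{prop:localclass} applies.
\end{proof}

\subsection{The sharp scattering bound}
\begin{proof}[Proof of theorem \ref{thm:bound}]
The function $L$ is nondecreasing and finite on $(0,M_{*})$, and $L(M)\sim M^{2}$ near zero. So \eqref{eq:order} follows from \eqref{eq:twosided}. Below, $o(1)$ refers to the limit $\delta\to0$.

\medskip\noindent\textbf{Upper bound.}
Let $M(u)\leq M_{*}-\delta$. We may assume that $2S_{0}<S(u)<\infty$. Form a chain on the compact interval where both $S_{\leq t}(u)$ and $S_{\geq t}(u)$ are at least $S_{0}$. This is possible by \eqref{eq:middle}, and $S(u)\leq2S_{0}+\sum_{n}S_{J_{n}}(u)$.

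Take $\eta=\delta^{1/6}$. By lemma \ref{lem:decay}, we have $\sd_{n}\leq\eta$ once we discard $O(\delta^{-1/3})$ indices at each end. The discarded indices contribute $O(\delta^{-1/3})$ to $S(u)$. Since $\eta^{10}=o(\delta)$, \eqref{eq:Riccati} gives, for the remaining indices,
\[
\cM_{n+1}-\cM_{n}\geq h_{n}\coloneqq(2-o(1))\,\sigma_{n}^{2}\big(\sigma_{+}^{-2}\cM_{n}^{2}+\delta\big).
\]
We have $h_{n}=o(|\cM_{n}|+\sqrt{\delta})$, so $\sigma_{+}^{-2}s^{2}+\delta$ is constant up to a factor $1+o(1)$ on $[\cM_{n},\cM_{n}+h_{n}]$. These intervals have disjoint interiors. Therefore
\[
(2-o(1))\sum_{n}\sigma_{n}^{2}\leq\int_{\R}\frac{ds}{\sigma_{+}^{-2}s^{2}+\delta}=\frac{\pi\sigma_{+}}{\sqrt{\delta}}.
\]
By \eqref{eq:chain}, $S_{J_{n}}(u)\leq(\nu_{+}+o(1))\sigma_{n}^{2}$. This proves the upper bound in \eqref{eq:twosided}.

By lemma \ref{lem:step} and \eqref{eq:closeQ}, consecutive $Q_{n}$ in the remaining range differ by $o(1)$ modulo phase. If $\cG$ is finite modulo phase, they all agree with a single $Q$ modulo phase. We may then replace $\nu_{+}$ and $\sigma_{+}$ by $\nu(Q)$ and $\sigma(Q)$ above, which gives the upper bound in \eqref{eq:exact}.

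\medskip\noindent\textbf{Lower bound.}
Fix $Q\in\cG$, and let $u(0)=c_{\delta}Q$, where $c_{\delta}^{2}=1-\delta/M_{*}$. Then $u$ is a global Schwartz solution with $M(u)=M_{*}-\delta$ and $E(u)=c_{\delta}^{2}\delta$. As in \eqref{eq:Banica}, $\ip{\sA Q,Q}=0$. So the virial identity gives
\[
V(t)\coloneqq\|xu(t)\|_{2}^{2}=c_{\delta}^{2}\big(\sigma(Q)^{2}+4\delta t^{2}\big).
\]
Fix $T>0$. By the uncertainty principle, $E(u)/\|\nabla u(t)\|_{2}^{2}\lesssim\delta V(t)=o(1)$, uniformly for $|t|\leq T\delta^{-1/2}$. By lemma \ref{lem:GS}(i), a translate of a dilate of $u(t)$ lies within $o(1)$ of some $Q_{t}\in\cG$ in $H^{1}$. The functional
\[
f\mapsto\|f\|_{4}^{4}\inf_{y}\|(x-y)f\|_{2}^{2}=\frac{\|f\|_{4}^{4}}{2M(f)}\iint|x-x'|^{2}|f(x)|^{2}|f(x')|^{2}\,dx\,dx'
\]
is invariant under translations and dilations. By Fatou's lemma, it is lower semicontinuous on $H^{1}\setminus\{0\}$. Hence
\[
S(u)\geq\int_{|t|\leq T\delta^{-1/2}}\frac{\nu(Q_{t})\sigma(Q_{t})^{2}-o(1)}{\sigma(Q)^{2}+4\delta t^{2}}\,dt.
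\]
Choose $Q$ with $\sigma(Q)=\sigma_{-}$. Letting $\delta\to0$ and then $T\to\infty$ gives the lower bound in \eqref{eq:twosided}.

If $\cG$ is finite modulo phase, continuity in $t$ shows that $Q_{t}=Q$ modulo phase, for any choice of $Q$. Then $\liminf_{\delta\to0}\sqrt{\delta}\,L(M_{*}-\delta)\geq\frac{\pi}{2}\nu(Q)\sigma(Q)$. Maximizing over $Q$ completes the proof of \eqref{eq:exact}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ban} V. Banica, \emph{Remarks on the blow-up for the Schr\"odinger equation with critical mass on a plane domain}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 3 (2004), 139--170.
\bibitem{BK} M. Ben-Artzi and S. Klainerman, \emph{Decay and regularity for the Schr\"odinger equation}, J. Anal. Math. 58 (1992), 25--37.
\bibitem{Cal} A.-P. Calder\'on, \emph{Commutators of singular integral operators}, Proc. Nat. Acad. Sci. U.S.A. 53 (1965), 1092--1099.
\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001), 409--425.
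\bibitem{Cip} R. Cipolatti, \emph{On the existence of standing waves for a Davey-Stewartson system}, Comm. Partial Differential Equations 17 (1992), 967--988.
\bibitem{CS} P. Constantin and J.-C. Saut, \emph{Local smoothing properties of dispersive equations}, J. Amer. Math. Soc. 1 (1988), 413--439.
\bibitem{DS} A. Davey and K. Stewartson, \emph{On three-dimensional packets of surface waves}, Proc. Roy. Soc. London Ser. A 338 (1974), 101--110.
\bibitem{Dod15} B. Dodson, \emph{Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. 285 (2015), 1589--1618.
\bibitem{Dod16} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^{2}$-critical, nonlinear Schr\"odinger equation when $d=2$}, Duke Math. J. 165 (2016), 3435--3516.
\bibitem{Dod21} B. Dodson, \emph{The $L^{2}$ sequential convergence of a solution to the mass-critical NLS above the ground state}, arXiv:2101.09172.
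\bibitem{Dod23} B. Dodson, \emph{A determination of the blowup solutions to the focusing NLS with mass equal to the mass of the soliton}, Ann. PDE 9 (2023); arXiv:2106.02723.
\bibitem{DM} T. Duyckaerts and F. Merle, \emph{Scattering norm estimate near the threshold for energy-critical focusing semilinear wave equation}, Indiana Univ. Math. J. 58 (2009), 1971--2001.
\bibitem{DMR} T. Duyckaerts, F. Merle, and S. Roudenko, \emph{Maximizers for the Strichartz norm for small solutions of mass-critical NLS}, arXiv:1007.0297.
\bibitem{Fan} C. Fan, \emph{The $L^{2}$ weak sequential convergence of radial mass critical NLS solutions with mass above the ground state}, arXiv:1607.04194.
\bibitem{GS} J.-M. Ghidaglia and J.-C. Saut, \emph{On the initial value problem for the Davey-Stewartson systems}, Nonlinearity 3 (1990), 475--506.
\bibitem{KM} C. E. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. 166 (2006), 645--675.
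\bibitem{KLVZ} R. Killip, D. Li, M. Visan, and X. Zhang, \emph{Characterization of minimal-mass blowup solutions to the focusing mass-critical NLS}, SIAM J. Math. Anal. 41 (2009), 219--236.
\bibitem{Kwong} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^{p}=0$ in $\R^{n}$}, Arch. Rational Mech. Anal. 105 (1989), 243--266.
\bibitem{LZLW} X. Li, J. Zhang, S. Lai, and Y. Wu, \emph{The sharp threshold and limiting profile of blow-up solutions for a Davey-Stewartson system}, J. Differential Equations 250 (2011), 2197--2226.
\bibitem{Lieb} E. H. Lieb, \emph{On the lowest eigenvalue of the Laplacian for the intersection of two domains}, Invent. Math. 74 (1983), 441--448.
\bibitem{Ma} Z. Ma, \emph{Scattering norm estimate near the threshold for the energy-subcritical NLS}, arXiv:2509.01505.
\bibitem{MMRZ} Z. Ma, C. Miao, M. Rosenzweig, and J. Zheng, \emph{Global well-posedness and scattering for mass-critical Hartree equation}, arXiv:2609.28454.
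\bibitem{MMZ} Z. Ma, C. Miao, and J. Zheng, \emph{Classification of minimal-mass blowup solutions to the mass-critical Hartree equation at the $L^{2}$-critical level}, arXiv:2610.15460.
\bibitem{Merle} F. Merle, \emph{Determination of blow-up solutions with minimal mass for nonlinear Schr\"odinger equations with critical power}, Duke Math. J. 69 (1993), 427--454.
\bibitem{MV} F. Merle and L. Vega, \emph{Compactness at blow-up time for $L^{2}$ solutions of the critical nonlinear Schr\"odinger equation in 2D}, Internat. Math. Res. Notices (1998), 399--425.
\bibitem{PSSW} G. C. Papanicolaou, C. Sulem, P.-L. Sulem, and X. P. Wang, \emph{The focusing singularity of the Davey-Stewartson equations for gravity-capillary surface waves}, Phys. D 72 (1994), 61--86.
\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 42 (2009), 261--290.
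\bibitem{Rich} G. Richards, \emph{Mass concentration for the Davey-Stewartson system}, arXiv:0909.0492.
\bibitem{Ros} M. Rosenzweig, \emph{Global well-posedness and scattering for the elliptic-elliptic Davey-Stewartson system at $L^{2}$-critical regularity}, arXiv:1808.01955.
\bibitem{SZ} Q. Su and Z. Zhao, \emph{Global well-posedness and scattering for the three-dimensional defocusing cubic Schr\"odinger equation in $H^{s}$, $s>\frac12$}, arXiv:2609.24830.
\bibitem{TVZ} T. Tao, M. Visan, and X. Zhang, \emph{Minimal-mass blowup solutions of the mass-critical NLS}, Forum Math. 20 (2008), 881--919.
\bibitem{Visan} M. Visan, \emph{Global well-posedness and scattering for the defocusing cubic nonlinear Schr\"odinger equation in four dimensions}, Int. Math. Res. Not. (2012), 1037--1067.
\bibitem{Wang} J. Wang, \emph{A new proof of global well-posedness for the mass-critical nonlinear Schr\"odinger equation and its extension to Hamiltonian systems}, arXiv:2611.41180.
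\end{thebibliography}

\end{document}
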